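\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,slashed,hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\dr}{\mathrm d}
\newcommand{\Db}{\overline D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sT}{\mathsf T}
\newcommand{\sM}{\mathsf M}
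\newcommand{\sS}{\mathsf S}
\newcommand{\ff}{\mathsf f}
\newcommand{\sn}{\mathsf n}
\newcommand{\bL}{\mathbf L}
\newcommand{\bX}{\mathbf X}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Scale-invariant stability for the massless EV-system]{Stability of Minkowski space-time with massless Vlasov matter for scale-invariant data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Minkowski space is shown to be globally stable for the massless Einstein--Vlasov system under perturbations that are small in a scale-invariant norm. The initial metric need not converge at infinity, and the energy density may be of size $\epsilon r^{-2}$, so that the total mass can be infinite. This threshold is sharp. If the data decay at a rate $r^{-\gamma}$ with $\gamma<1$, or more slowly, the metric converges to the flat one at the same rate. The proof uses wave coordinates together with one exact null cone. At top order, the pure gauge part of the metric is estimated by duality, and the interaction with the particles that concentrate on the cone is removed by a normal form.
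\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Stability of Minkowski space and the decay of the data}
The stability theorems of Christodoulou--Klainerman \cite{CK} and Lindblad--Rodnianski \cite{LR} concern data which are Schwarzschildean to leading order. In vacuum, this hypothesis has been weakened several times. Bieri \cite{Bi} reached the rate $r^{-1/2}$. Every rate $r^{-\gamma}$, $\gamma>0$, was treated by Shen \cite{Sh1}, then by Luk--Oh--Warnick \cite{LOW} and, in wave coordinates, by LeFloch--Ma \cite{LM}. At the scale-invariant endpoint $\gamma=0$, Shen \cite{Sh3} proved global stability when the sizes of the data on dyadic annuli are square summable. When these sizes are only uniformly small, he proved stability of the exterior region \cite{Sh2}; the interior region is listed as open in \cite{Sh3}.

The results for collisionless matter require much more decay. For massive particles, see \cite{RR} in spherical symmetry and \cite{FJS2,LT,Wa} in general. The slowest rate for the metric in these works is close to $r^{-1}$.

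\subsection{The massless Einstein--Vlasov system}
The unknowns are a Lorentzian metric $g$ and a function $f\ge0$ on the bundle of future null covectors. The function $f$ is constant along the geodesic flow, and
\begin{equation}\label{EV}
\mathrm{Ric}^{\mu\nu}=T^{\mu\nu},\qquad T^{\mu\nu}=\int_{\R^3} f\,v^\mu v^\nu\,\frac{\dr v_1\dr v_2\dr v_3}{\sqrt{|g|}\,v^0}.
\end{equation}
The scalar curvature is absent because $T$ is trace free.

For compactly supported $f$, stability of Minkowski space is due to Dafermos \cite{Da} in spherical symmetry and to Taylor \cite{Ta} in general; hyperboloidal data are treated in \cite{JTV}. The closest result to ours, and to our knowledge the strongest one available, is the theorem of Bigorgne, Fajman, Joudioux, Smulevici and Thaller \cite{BFJST}. It needs no support condition. It assumes a Schwarzschild tail for the metric and finite spatial moments of order greater than $18$ for $f$.

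\subsection{The main result}
For an initial distribution $\mathring f$ and $\omega\in\Sp$, let $\mathring\cI(x,\omega)=\int_0^\infty\mathring f(x,E\omega)E^3\dr E$. Let $e$ be the Euclidean metric.

\begin{theorem}[Main theorem, rough version]\label{rough}
Let $(\R^3,\mathring g,\mathring k,\mathring f)$ be smooth initial data for \eqref{EV}. Suppose that
\[
\mathring g-e,\qquad \langle r\rangle\mathring k,\qquad \langle r\rangle^2\mathring\cI
\]
are uniformly small, together with $14$ of their derivatives with respect to $\langle r\rangle\partial_x$ and $\partial_\omega$. Then the maximal development is causally geodesically complete and uniformly close to Minkowski space. If these quantities also tend to zero as $r\to\infty$, the metric converges to the Minkowski metric.
\end{theorem}

The full statement is Theorem \ref{main}. No unbounded growth of the three quantities can be allowed (Proposition \ref{sharp}). For $\mathring f=0$, the theorem answers the question from \cite{Sh3} recalled above, for data with sufficiently many derivatives.

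\subsection{Technical aspects}
Several of our tools are taken from earlier work. The hierarchy between metric components is the weak null structure of \cite{LR}, and the weight in the energy identities is Alinhac's ghost weight \cite{Al}. Commutation of the Vlasov equation with complete lifts comes from \cite{FJS1}, and weights conserved by the free flow are used in \cite{FJS1,BFJST}. Coordinates following a displaced light cone appear in \cite{Li,LM}. The gain of regularity from the Raychaudhuri equation is that of \cite{CK}. Integrating out the energy of massless particles is classical in radiative transfer; see \cite{MG} for \eqref{EV} in spherical symmetry.

Without decay, the light cones move by $\epsilon t$. We straighten a single one of them, $\cC$. Let $t\rho$ be the regularized distance to $\cC$. Two difficulties then arise at top order.

\subsubsection{The pure gauge polarization}
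The quantity $t\partial g$ is only $O(\epsilon\rho^{-\kappa})$, where $\kappa>0$ is small. The top order source therefore fails to be uniformly in $L^2$. The failure is confined to tensors $\ell\otimes\xi+\xi\otimes\ell$ with $\ell$ normal to $\cC$. We solve a separate wave equation for $\xi$, and show by duality that the loss affects only its transversal derivative (Proposition \ref{wave}).

\subsubsection{Concentration of the particles}
Particles near $\cC$ travel in an angle of size $\rho$. The top order angular force on them has to be divided by $\rho$, which costs a derivative. The corresponding term in \cite{BFJST} is responsible for a growth $t^{1/2+\delta}$. We show that the force is a derivative along the generators of $\cC$, up to harmless terms (Proposition \ref{nf}), and absorb it into the unknown. The underlying structure of the null-null metric component is the one used for rough wave equations in \cite{KR,ST}.

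\section{Statement of the results and outline of the paper}

\subsection{The Cauchy problem in wave coordinates and initial data}
The \emph{intensity}
\[
\cI(t,x,v)=\int_0^\infty f(t,x,Ev)E^3\,\dr E
\]
is homogeneous of degree $-4$ in $v$. It solves the Vlasov equation, since dilations of $v$ only reparametrize null geodesics. It also determines $T$: in \eqref{EV} one may replace $f$ by $\cI$ and $\R^3$ by the sphere $|v|=1$. We call the data smooth if $\mathring g,\mathring k,\mathring\cI$ are smooth and $\mathring f\ge0$ is measurable. Initial data always satisfy the constraints.

We pose the data on $\{t=1\}$, with unit lapse and zero shift, and choose $\partial_tg_{0\mu}$ so that the wave gauge $\partial_\mu(\sqrt{|g|}g^{\mu\nu})=0$ holds. Put $h^{\mu\nu}=g^{\mu\nu}-\eta^{\mu\nu}$, where $\eta$ is the Minkowski metric. Throughout,
\[
\cP=t^2\Box_g,\qquad \sT=t^2T,\qquad \Gamma=t\times(\text{Christoffel symbols in wave coordinates}),
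\]
where $\Box_g$ is the scalar wave operator. Bochner's formula for $\langle\nabla x^\mu,\nabla x^\nu\rangle$ gives the reduced equations
\begin{equation}\label{red}
\cP h=Q(\Gamma,\Gamma)+2\sT,\qquad Q(\Gamma_1,\Gamma_2)^{\mu\nu}=\langle\Gamma_1^\mu,\Gamma_2^\nu\rangle+\langle\Gamma_2^\mu,\Gamma_1^\nu\rangle .
\end{equation}
Brackets denote full contraction with $g$.

We use the standard local theory \cite{CB,Ri}: existence, uniqueness, finite speed of propagation, propagation of the gauge, and continuation while $h$ is small and $h,\cI|_{|v|=1}$ are bounded in $C^3$. To apply it, replace $\mathring f$ by $\mathring\cI(x,v/|v|)F(|v|)$, where $0\le F\in C_c^\infty(0,\infty)$ and $\int FE^3\dr E=1$. This leaves $g$ and $\cI$ unchanged. The original $f$ is recovered by transport along the geodesic flow.

\subsection{Detailed statement of the main theorem}
For $R=1,2,4,\dots$ set
\[
\mathcal D_m(R)=\|\mathring g(R\,\cdot)-e\|_{H^{m+1}(\mathcal A)}+R\|\mathring k(R\,\cdot)\|_{H^m(\mathcal A)}+R^2\|\mathring\cI(R\,\cdot,\cdot)\|_{H^m(\mathcal A\times\Sp)},
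\]
where $\mathcal A=\{|x|<2\}$ if $R=1$ and $\mathcal A=\{\frac12<|x|<2\}$ otherwise. A \emph{weight of order} $\gamma$ is a nonincreasing function $w$ on $[1,\infty)$ with $w(1)=1$ and $R^\gamma w(R)$ nondecreasing. The main case is $w\equiv1$.

\begin{theorem}[Main theorem, complete version]\label{main}
Let $N\ge11$ and $0\le\gamma<1$, and let $\kappa>0$ be small in terms of $N,\gamma$. There are $\epsilon_0,C>0$ with the following property. Let $w$ be a weight of order $\gamma$, and consider smooth data for \eqref{EV} on $\R^3$ such that
\begin{equation}\label{data}
\mathcal D_{N+2}(R)\le\epsilon\,w(R)\quad\text{for all }R,\qquad\epsilon\le\epsilon_0 .
\end{equation}
Then the maximal development is causally geodesically complete and has global wave coordinates $(t,x)\in\R^{1+3}$. For $t\ge1$, the outgoing null hypersurface issued from $\{t=r=1\}$ is a smooth graph $r=t(1+\varphi)$ with $|\varphi|\le C\epsilon$. With $u=t(1+\varphi)-r$,
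\begin{equation}\label{concl}
|h|\le C\epsilon\,w(t+r),\qquad
|\partial h|\le\frac{C\epsilon\,\widetilde w(\langle u\rangle)}{(t+r)^{1-\kappa}\langle u\rangle^{\kappa}},\qquad
|T|\le\frac{C\epsilon\,w(\langle u\rangle)}{(t+r)^{2-\kappa}\langle u\rangle^{\kappa}} .
\end{equation}
Here $\widetilde w=w$ if $\gamma<\frac12$, and $\widetilde w=w^{1/2}$ otherwise. The norms \eqref{H}--\eqref{F}, formed with $\widetilde w$, are at most $C\epsilon$ for all times.
\end{theorem}

If $\mathcal D_{N+2}(R)\le\epsilon$ tends to zero, it is dominated by $\epsilon w(R)$ for a weight of order $\frac14$ tending to zero. So Theorem \ref{rough} follows.

\begin{rem}
The smallness conditions of \cite[Theorem 2.1]{BFJST} imply \eqref{data} with $N=11$ and $w=R^{-\gamma}$, for any fixed $\gamma<1$. For $\mathring\cI$, use $W^{16,1}\subset H^{13}$ in dimension five. We do not reprove the weighted energy bounds which \cite{BFJST} derives from its stronger hypotheses. We have not optimized $N$; the vacuum results \cite{Sh1,Sh3} need far fewer derivatives.
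\end{rem}

\begin{rem}
The following data have infinite mass and are conical at infinity. Take $\mathring k=0$ and
\[
\mathring g=\Big(1-\epsilon+\epsilon\frac{\arctan r}{r}\Big)^{-1}\dr r^2+r^2g_{\Sp},\qquad
\mathring f=\frac{\epsilon F(|v|_{\mathring g})}{4\pi(1+r^2)},
\]
with $F$ as above. The scalar curvature is $2\epsilon/(1+r^2)$, so the constraints hold, and $\mathcal D_m(R)\approx\epsilon$ for all $R$.
\end{rem}

The next statement is a variant of a scaling argument given in \cite{Sh3} for power weights.

\begin{prop}\label{sharp}
Let $w\ge1$ tend to infinity. For all $m$ and $\epsilon>0$ there are data with $\mathcal D_m(R)\le\epsilon w(R)$ whose maximal development is null geodesically incomplete.
\end{prop}
\begin{proof}
Li and Yu \cite{LY} constructed smooth vacuum data on $\R^3$ which equal $(e,0)$ on a ball around the origin, equal a Kerr slice near infinity, and develop a trapped surface. Their rescalings $(\mathring g(2^{-j}x),2^{-j}\mathring k(2^{-j}x))$ have $\mathcal D_m(R)=0$ for $R\ll2^j$, and $\mathcal D_m(R)$ is bounded uniformly in $j,R$. Take $j$ large and apply Penrose's theorem \cite{Pe}.
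\end{proof}

\subsection{Organization of the paper}
Sections \ref{sprel} and \ref{sboot} set up the bootstrap. The equations are commuted in Sections \ref{smetric} and \ref{svlasov}, and Section \ref{slin} contains the linear estimates. The assumptions on the metric, the cone and the particles are improved in Sections \ref{simp}, \ref{scone} and \ref{sf}. Section \ref{send} concludes.

Until Section \ref{send}, $w$ has order $\gamma<\frac12$. We assume $\kappa\le(1-2\gamma)/(24N)$, impose one more smallness condition on $\kappa$ in Proposition \ref{wave}, and put $\kappa_0=4^{-N}\kappa$. Implicit constants depend only on $N,\gamma,\kappa$.

\section{Preliminaries}\label{sprel}

\subsection{Coordinates adapted to the cone}
Write the outgoing null hypersurface $\cC$ issued from $\{t=r=1\}$ as $r=t(1+\varphi(\log t,x/r))$. The function $\varphi$ solves an eikonal equation with zero data, and remains smooth while it is small in $C^2$. Fix $\chi\in C_c^\infty(\frac12,\frac32)$ equal to $1$ on $[\frac34,\frac54]$. Define $y,\tau,z$ by
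\[
x=\big(1+\chi(|z|)\varphi(\tau,\hat z)\big)y,\qquad \tau=\log t,\qquad z=y/t,\qquad \hat z=z/|z| .
\]
Let $s(z)$ be smooth, equal to $|z|-1$ for $|z|\ge\frac12$, and at most $-\frac12$ elsewhere. Put
\[
q=ts,\qquad\rho=(s^2+t^{-2})^{1/2},\qquad
\cR=\{0\le\tau\le\tau_*,\ |z|\le4\},\qquad \cW=\cR\cap\{|s|\le\tfrac14\}.
\]
Thus $\cC=\{s=0\}$ and $t\rho=\langle q\rangle$. In $\cW$ we use the coordinates $(\tau,s,\hat z)$. Unless stated otherwise, tensor components are those of the wave coordinates, regarded as scalar functions of $(\tau,z)$.

We fix two cutoffs. The function $\chi_1(s)$ equals $1$ for $|s|\le\frac18$ and is supported in $|s|<\frac14$. The function $\zeta(\tau,z)$ equals $1$ on $\{\tau\ge1,|z|\le2\}$ and vanishes near $\tau=0$ and for $|z|\ge3$. A function with these two vanishing properties is called \emph{localized}.

\subsection{Commutation vector fields}
Let $\Box$ be the flat wave operator in $(t,y)$. Let $Z$ denote any of the eleven fields
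\[
\partial_t,\quad\partial_{y^i},\quad\Omega_{ij}=y^i\partial_{y^j}-y^j\partial_{y^i},\quad\Omega_{0i}=t\partial_{y^i}+y^i\partial_t,\quad S=\partial_\tau .
\]
We write $\Omega$ for a rotation $\Omega_{ij}$, and $D=(t\partial_t,t\partial_y)$, $\Db=(\partial_\tau,\Omega)$. The symbol $Z^{\le j}u$ stands for all $Z^Iu$ with $|I|\le j$.

In $\cW$, the families $Z$ and $(\Db,s\partial_s,t^{-1}\partial_s)$ are combinations of each other with coefficients smooth in $(z,1/t)$. For $|s|\ge\frac18$ the same is true of $Z$ and $D$. Hence $|Zu|\approx|\Db u|+\rho|Du|$. With such coefficients $c$,
\begin{equation}\label{flat}
[Z,D]=\sum cD,\qquad t^2\Box Z=(Z+c)\,t^2\Box,\qquad
t^2\Box=2(\partial_\tau-s\partial_s)\partial_s+\sum cZ^{\le2}\ \text{ in }\cW .
\end{equation}

\subsection{Analysis on the bundle of null directions}
From now on $v$ is the momentum conjugate to $y$. Set
\[
\ff(\tau,z,\omega)=t^2\,\cI|_{v=\omega},\qquad X_0=\partial_\tau+(\omega-z)\cdot\partial_z,\qquad d=(|z-\omega|^2+t^{-2})^{1/2},\qquad\vartheta=\omega-\hat z .
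\]
The free equation is $X_0\ff=2\ff$, and $X_0d=-d$. We have $d\gtrsim\rho$, and $d\approx\rho+|\vartheta|$ in $\cW$.

Let $\partial_\omega$ be the gradient on $\Sp$. The lifts $\widehat Z$ are $\widehat\Omega_{ij}=\Omega_{ij}+\omega_i\partial_{\omega_j}-\omega_j\partial_{\omega_i}$ and $\widehat\Omega_{0i}=\Omega_{0i}+\partial_{\omega_i}$, with $\widehat Z=Z$ in the other cases. Let $W$ denote any $\widehat Z$ or any of
\[
Y_i=(|z|^2-1)\partial_{z^i}.
\]
A \emph{symbol} is a function which is bounded together with all its $W$-derivatives. Let $\cM$ be the span of the $W$ over the symbols.

Each $W$ maps the functions $(z-\omega,1/t)$ to smooth combinations of themselves, and likewise $(s,1/t)$. Therefore $|W^Id|\lesssim d$ and $|W^I\rho|\lesssim\rho$, and $(z-\omega)/d$, $\rho/d$, $s/\rho$, $1/(t\rho)$ are symbols. So is $\vartheta/d$ in $\cW$.

\begin{lemma}\label{module}
The fields $\rho\partial_z$, $d\,\partial_\omega$ and $[W,W']$ belong to $\cM$. Moreover, with $c$ smooth in $(z,\omega,1/t)$,
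\begin{equation}\label{X0}
[X_0,\widehat Z]=cX_0,\qquad [X_0,Y_i]=-Y_i+2\big(\omega^j\widehat\Omega_{ji}-\widehat\Omega_{0i}+z^iX_0\big).
\end{equation}
\end{lemma}
\begin{proof}
We have $\rho\partial_z=(s/\rho)s\partial_z+(t\rho)^{-1}\partial_y\in\cM$. The $\widehat Z$ span a Lie algebra, and $[W,Y_i]$ is a smooth combination of $\partial_\tau$, $s\partial_z$ and $t^{-1}\partial_z$. Expanding $z^i\widehat\Omega_{0i}$, $\varepsilon_{ijk}z^i\widehat\Omega_{jk}$, $z^j\widehat\Omega_{ji}-\widehat\Omega_{0i}$ and $t^{-1}\widehat\Omega_{0i}$ shows, in turn, that
\[
z\cdot\partial_\omega,\qquad(z\times\omega)\cdot\partial_\omega,\qquad(z\cdot\omega-1)\partial_\omega,\qquad t^{-1}\partial_\omega
\]
lie in $\cM$. To obtain $d\,\partial_\omega$, divide by $d$ the identity
\[
d^2\partial_\omega=(z-(z\cdot\omega)\omega)\,z\cdot\partial_\omega+(z\times\omega)\,(z\times\omega)\cdot\partial_\omega+\big((z\cdot\omega-1)^2+t^{-2}\big)\partial_\omega .
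\]
Next, $X_0=t(\partial_t+\omega\cdot\partial_y)$, and each $\widehat Z$ commutes with $\partial_t+\omega\cdot\partial_y$ up to the multiple $0$, $1$ or $\omega_i$ of this field. Finally,
\[
[X_0,Y_i]=-Y_i+2(z\cdot\omega-1)\partial_{z^i},\qquad \omega^j\widehat\Omega_{ji}-\widehat\Omega_{0i}=(z\cdot\omega-1)\partial_{z^i}-z^iX_0 .\qedhere
\]
\end{proof}

\subsection{Norms and functional inequalities}
For a function on $\cR$, $\cW$, or their product with $\Sp$, put
\[
\|u\|=\sup_{1\le\sigma\le\tau_*}w(e^\sigma)^{-1}\|u\|_{L^2(\sigma-1\le\tau\le\sigma)},
\]
with measure $\dr\tau\dr z$ or $\dr\tau\dr z\dr\omega$. The norm $\|u\|_\cC$ is defined in the same way on $\{s=0\}$. Suppose that $E,B\ge0$, $E(0)=0$ and $E'+2\gamma'E+B\le G$, with $\gamma'>\gamma$. Since $w(e^{\sigma'})\le e^{\gamma(\sigma-\sigma')}w(e^\sigma)$ for $\sigma'\le\sigma$, Gr\"onwall's lemma gives
\begin{equation}\label{gron}
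\sup_\sigma w(e^\sigma)^{-2}\int_{\sigma-1}^\sigma(E+B)\lesssim\sup_\sigma w(e^\sigma)^{-2}\int_{\sigma-1}^\sigma|G| .
\end{equation}
Radial integration and Hardy's inequality give
\begin{equation}\label{hardy}
\|\rho^{-3/8}u\|+\|u\|_\cC\lesssim\|\rho^{8\kappa}Du\|+\|u\|,\qquad
\|s^{-1}(u-u|_\cC)\|\lesssim\|\partial_su\|\ \text{ in }\cW .
\end{equation}
The term $\|u\|$ can be omitted if $u$ is localized.

\begin{lemma}\label{interp}
If $\|\rho^{8\kappa}Z^{\le N}u\|\le1$, then $|Z^{\le N-3}u|\lesssim w(t)\rho^{-1/2-8\kappa}$. If also $|u|\le w(t\rho)\rho^{-\kappa}$, then $\|\rho^{-2\kappa}Z^{\le N-1}u\|\lesssim1$.
\end{lemma}
\begin{proof}
Cut the slab $\{\sigma-1\le\tau\le\sigma\}$ along dyadic values of $\pm s$ into pieces on which $\rho\approx2^{-l}$, the innermost piece being $|s|\lesssim e^{-\sigma}$. After dilating $s$ by $2^l$, the pieces have bounded geometry and the $Z$ are equivalent to all derivatives. The first claim is the Sobolev inequality in dimension four.

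On one piece, the $L^2$ norms of $u$ and $Z^{\le N}u$ are at most a multiple of $w(e^\sigma)2^{-l(1/2-\gamma-\kappa)}$ and $w(e^\sigma)2^{8\kappa l}$. We have $(\frac12-\gamma-\kappa)/N\ge11\kappa$. By interpolation, the norm of $Z^{\le N-1}u$ is $O(w(e^\sigma)2^{-3\kappa l})$. Sum over $l$.
\end{proof}

For $\theta>0$ and $0<\nu\le e^{-\tau_*}/8$, define the ghost weight $A(s)$ by $A(0)=0$ and
\[
A'=\theta(|s|+\nu)^{-3/4}\mathbf 1_{|s|\le1/8}+\theta\nu^{-1}\mathbf 1_{|s|\le\nu}.
\]
Uniformly in $\nu$,
\begin{equation}\label{ghost}
|A|+|sA'|\lesssim\theta,\qquad A'\gtrsim\theta\rho^{-3/4}\ \text{ for }|s|\le\tfrac18 .
\end{equation}
As $\nu\to0$, a bound on $\int A'u^2$ also bounds $\theta\int_\cC u^2$.

\section{Bootstrap assumptions}\label{sboot}

Let $\fm=1+d\rho^{-1/4}$, and define
\begin{align}
\mathcal H&=\|\rho^{8\kappa}DZ^{\le N}h\|+\|\rho^{-1/4}Z^{\le N+1}h\|+\sup_\cR\frac{\rho^\kappa}{w(t\rho)}|DZ^{\le N-5}h|,\label{H}\\
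\Phi&=\|\Db^{\le N+2}\varphi\|_\cC,\\
\cF&=\|d^{1+2\kappa}\fm\,W^{\le N}\ff\|+\|d^{1+2\kappa}|\vartheta|\,W^{\le N}\ff\|_\cC+\sup_{\cR\times\Sp}\frac{d^{2+\kappa_0}}{w(td)}|W^{\le N-5}\ff| .\label{F}
\end{align}

\begin{lemma}\label{known}
The solution exists on $\{1\le t\le e^2\}\cup\{t\ge1,\ r\ge\frac32t\}$. There, $|h|+\langle r\rangle|\partial h|+\langle r\rangle^2\cI|_{|v|=1}\lesssim\epsilon w(\langle r\rangle)$. Moreover $\|\Db^{\le N+2}\varphi\|_{L^2(\tau\le2)}\lesssim\epsilon$, and
\[
\|D^{\le N+2}h\|+\|(D,\partial_\omega)^{\le N+1}\ff\|\lesssim\epsilon\qquad\text{on }\cR\cap\big(\{\tau\le2\}\cup\{|z|\ge2\}\big).
\]
This holds for weights of any order $\gamma<1$.
\end{lemma}
\begin{proof}
If the speed of light is at most $1.1$, the past of a point of this region with $\langle r\rangle\approx R$ meets $\{t=1\}$ where $\langle r\rangle\approx R$. Rescale by $R$. We obtain a problem on a bounded time interval, with data of size $O(\epsilon w(R))$ in $H^{N+3}\times H^{N+2}\times H^{N+2}$. The local theory bounds $N+3$ space-time derivatives of $h$ and $N+2$ of $\cI$.

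For $\tau\le2$, the derivatives of $h$ of order at most $N+2$ therefore have $L^2$ traces of size $O(\epsilon)$ on $\cC$. The energy estimate for the eikonal equation gives the bound on $\varphi$. The change of variables is then of class $H^{N+2}$, and its lift to directions is of class $H^{N+1}$. Both are the identity for $|z|\ge2$.
\end{proof}

In particular, this region contributes $O(\epsilon)$ to \eqref{H}--\eqref{F}, and so does every term below in which a derivative falls on $\zeta$.

Assume that the solution and $\varphi$ exist up to some $\tau_*\ge2$, and that
\begin{equation}\label{boot}
\mathcal H+\Phi+\cF\le\delta,\qquad\epsilon\le\delta\ll1 .
\end{equation}
Put $\cK=\epsilon+\delta^2+\cF$, so that $\cK\lesssim\delta$. We will prove that $\mathcal H+\Phi\lesssim\cK$ and $\cF\lesssim\epsilon+\delta^2$.

Apply Lemma \ref{interp} to $Dh$ and integrate radially from $|z|=4$. Together with the Sobolev inequality on $\cC$, this gives
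\begin{equation}\label{low}
|Z^{\le N-3}h|+|\Db^{\le N}\varphi|\lesssim\delta w(t),\qquad\|\rho^{-2\kappa}DZ^{\le N-1}h\|\lesssim\delta .
\end{equation}
Let $\cB$ be the class of functions $a$, on $\cR$ or on a part of it, such that
\[
|Z^{\le N-4}a|\lesssim\delta w(t),\qquad|DZ^{\le2}a|\lesssim\delta\rho^{-\kappa},\qquad\|\rho^{-1/4}Z^{\le N}a\|\lesssim\delta .
\]
It contains $Z^{\le1}h$ and, for $|z|\ge\frac12$, $\Db^{\le2}\varphi$. If at most $N+1$ derivatives are distributed over a product, then at most one factor receives more than $N-5$. We always estimate the other factors pointwise. In particular $\cB$ is an algebra, stable under smooth functions that vanish at $a=0$.

From now on, $c$ denotes any smooth function of $(z,1/t,h,\Db^{\le1}\varphi)$, and also of $\omega$ in phase space. Then $c\cB\subset\cB$ and $|Dc|\lesssim\rho^{-\kappa}$.

\section{Preliminary analysis of the metric coefficients}\label{smetric}

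\subsection{The wave gauge condition}
In $\cW$, moving indices with $g$, set
\[
\ell_\mu=\frac{\partial q}{\partial x^\mu},\quad\lambda=\ell^0,\quad L=t\ell^\mu\partial_{x^\mu},\quad\fg=\ell^\mu\ell_\mu,\quad\fG=\sqrt{|g|}\,\fg,\quad n=\partial_sh,\quad\Lambda^\mu_\beta=\Gamma^\mu_{\alpha\beta}\ell^\alpha .
\]
We have $\lambda=1+O(\delta)$, and $\fg=0$ on $\cC$. The generator of $\cC$ is $\bL=L/\lambda=\partial_\tau+\beta$, with $\beta$ tangent to the spheres. We extend $\bL$ from $\cC$ to $\cW$ with coefficients independent of $s$. Since $\partial_sq=t$,
\begin{equation}\label{split}
t\partial_{x^\alpha}=\ell_\alpha\partial_s+V_\alpha,\qquad V_\alpha=\sum_Zc_\alpha^ZZ .
\end{equation}
Indeed $V_\alpha q=0$, so $V_\alpha$ is a combination of $\partial_\tau-s\partial_s$ and the rotations.

For a vector $\xi$ and a symmetric contravariant tensor $k$, put
\[
\ell\odot\xi=\ell\otimes\xi+\xi\otimes\ell,\qquad\bar k=k-\tfrac12(\tr_gk)g^{-1},\qquad\pi\xi=\xi-\lambda^{-1}\xi^0\ell,\qquad\Pi=\pi\otimes\pi .
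\]
Then $\Pi$ projects onto the spatial tensors, and $k=\Pi k+\ell\odot\xi$ for some $|\xi|\lesssim|k|$. Also
\begin{equation}\label{bar}
\overline{\ell\odot\xi}\,\ell=\fg\,\xi .
\end{equation}

\begin{lemma}\label{gauge}
The functions $\bar n\ell$, $\partial_s\fG$, $\fG/s$, $\fg/s$, $\fg n$, $\partial_s\fg$ and $\Lambda$ belong to $\cB$. Moreover
\begin{equation}\label{dsG}
\partial_s\fG=\sum_Z\mathcal A^Z(Zh)+c\,\Db^{\le1}\varphi,\qquad\mathcal A^Z(\ell\odot\xi)=c\,\fg\,\xi,
\end{equation}
where the $\mathcal A^Z$ are linear forms with coefficients of type $c$. On all of $\cR$,
\begin{equation}\label{P}
\cP=t^2\Box+\sum a\,DZ^{\le1},\qquad a\in\cB .
\end{equation}
\end{lemma}
\begin{proof}
The derivative of $\sqrt{|g|}g^{-1}$ is $\sqrt{|g|}\,\overline{\partial h}$. By \eqref{split}, the gauge condition thus reads
\[
(\bar n\ell)^\mu=-(\overline{V_\alpha h})^{\alpha\mu}\in\cB .
\]
Next, $\partial_s\fG=\sqrt{|g|}\,(\bar n(\ell,\ell)+2\ell^\mu\partial_s\ell_\mu)$. Here $\partial_s\ell_\mu$ is a function of $(z,\Db^{\le1}\varphi)$ that vanishes with $\Db^{\le1}\varphi$. With \eqref{bar}, this proves \eqref{dsG} and $\partial_s\fG\in\cB$.

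We have $\fG/s=\int_0^1(\partial_s\fG)(\tau,\alpha s,\hat z)\dr\alpha$ and $\alpha\rho(s)\le\rho(\alpha s)\le\rho(s)$. The dilation therefore costs at most $\alpha^{-1/2}$ in the bounds defining $\cB$, and $\fG/s,\ \fg/s\in\cB$. Then $\fg n=(\fg/s)s\partial_sh$ and $\partial_s\fg=|g|^{-1/2}\partial_s\fG+\frac12\fg\tr_gn$ are in $\cB$.

By \eqref{split},
\begin{equation}\label{Gam}
\Gamma=\Gamma[n]+B,\qquad B\in\cB,\qquad\Gamma[k]^\mu_{\alpha\beta}=-\tfrac12\big(\ell_\alpha k^\mu_\beta+\ell_\beta k^\mu_\alpha-\ell^\mu k_{\alpha\beta}\big).
\end{equation}
The claim on $\Lambda$ follows from
\begin{equation}\label{Gl}
\Gamma[n]\ell=-\tfrac12\big(\fg n+\bar n\ell\otimes\ell-\ell\otimes\bar n\ell\big).
\end{equation}

Let $G$ be the metric in the coordinates $(t,y)$. Then $\Box_g=G^{\mu\nu}\partial_\mu\partial_\nu+(\Box_gy^i)\partial_{y^i}$. The functions $G^{\mu\nu}-\eta^{\mu\nu}$ and $t\Box_gy^i=tg^{\mu\nu}\partial_{x^\mu}\partial_{x^\nu}y^i$ are in $\cB$. In $\cW$, the term of $\cP-t^2\Box$ with two derivatives $\partial_s$ is $\fg\partial_s^2=(\fg/s)(\partial_s\,s\partial_s-\partial_s)$. This gives \eqref{P}.
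\end{proof}

\subsection{The energy-momentum tensor}
\begin{lemma}\label{T}
We have $|Z^{\le N-5}\sT|\lesssim\cF\,w(t\rho)\rho^{-\kappa_0}$ and
\[
\|\rho^{2\kappa}Z^{\le N}\sT\|+\|Z^{\le N-1}\sT\|+\|\Pi Z^{\le N}\sT\|+\|\Db^{\le N}(\sT(\ell,\ell))\|_\cC\lesssim\cF .
\]
\end{lemma}
\begin{proof}
Write $\sT=\int c\,p\otimes p\,\ff\,\dr\omega$, where $p$ is the null vector associated with $\omega$, normalized by $p^0=1$. Its components are of type $c$. Integration by parts on $\Sp$ turns $Z$ into $\widehat Z+c$ under the integral. We have
\[
\int d^{-2-\kappa_0}\dr\omega\lesssim\rho^{-\kappa_0},\qquad\|d^{-1-2\kappa}\|_{L^2_\omega}\lesssim\rho^{-2\kappa},\qquad\|d^{-2\kappa}\|_{L^2_\omega}\lesssim1 .
\]
The first bound gives the pointwise claim. It also shows that the terms with at most $N-5$ derivatives on $\ff$ have norm $O(\cF)$. For the other terms, Cauchy--Schwarz and the second bound give $\|\rho^{2\kappa}Z^{\le N}\sT\|\lesssim\cF$. Lemma \ref{interp} then controls $Z^{\le N-1}\sT$.

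If $\omega=\hat z$ and $\fg=0$, then $p=\ell/\lambda$. Hence $\pi p=c\vartheta+c\fg$. The integrand of $\Pi\sT$ thus carries a factor $d$, and the third bound gives $\|Z^{\le N}\Pi\sT\|\lesssim\cF$. The commutator of $Z^I$ with $\Pi$ involves only $Z^{\le N-1}\sT$. On $\cC$ we have $\sT(\ell,\ell)=(\Pi\sT)(\ell,\ell)$, and the integrand carries two factors $\vartheta$, which the lifts of $\Db$ preserve. We conclude with the second term of $\cF$ and the trace bound in \eqref{hardy}.
\end{proof}

\subsection{Commutation formula for the Einstein equations}
Put $h_I=Z^Ih$ and $n_I=\partial_sh_I$. Write $\sn_j=\max_{|I|=j}|n_I|$, $\sn_{<j}=\sum_{i<j}\sn_i$ and $\Gamma(k)^\mu=\Gamma^\mu_{\alpha\beta}k^{\alpha\beta}$. We call a matrix $M$ \emph{admissible} if
\[
|Z^{\le1}M|+\rho^\kappa|DZ^{\le1}M|\lesssim\delta .
\]

\begin{prop}\label{comm}
For $|I|=j\le N$ we have, in $\cW$,
\begin{equation}\label{eqI}
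\cP h_I=(\sM n)_I+\ell\odot U_I+2Z^I\sT+E_I,\qquad(\sM k)_I=\sum_{|K|=j}m_{IK}k_K-2(\Lambda k_I+k_I\Lambda^{\mathsf t}),
\end{equation}
with admissible scalars $m_{IK}$. If $j\ge1$, then $U_I=\Gamma(n_I)$. If $j=0$, then $|U|\lesssim|\Pi n|^2+\delta|n|$. The errors satisfy $\|E_I\|\lesssim\cK$ and
\begin{equation}\label{Ept}
|E_I|\lesssim\cK\,w(t\rho)\rho^{-\kappa_0}+(\delta+\sn_{<j})\sn_{<j}\qquad(j\le N-5).
\end{equation}
Furthermore, $\|\cP h_I\|\lesssim\cK$ on $\cR$ if $j<N$, and on $\{|s|\ge\frac18\}$ if $j=N$.
\end{prop}
\begin{proof}
By \eqref{flat} and \eqref{P}, the difference $\cP h_I-(Z+c)^I\cP h$ is a sum of terms $c\,Z^ia\,DZ^lh$. Here $a\in\cB$ is scalar, $i+l\le j+1$ and $i,l\le j$. If $l=j$, split $D=c\partial_s+cZ$. The $\partial_s$ parts define the $m_{IK}$.

For any $\Gamma'$ which is symmetric in its lower indices, \eqref{Gam} gives
\begin{equation}\label{Qid}
2Q(\Gamma',\Gamma[k])=-2\big((\Gamma'\ell)k+k(\Gamma'\ell)^{\mathsf t}\big)+\ell\odot\Gamma'(k).
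\end{equation}
For $j\ge1$, the part of $(Z+c)^IQ(\Gamma,\Gamma)$ containing $\partial_sZ^jh$ is $2Q(\Gamma,\Gamma[n_I])$. So \eqref{eqI} holds, and $E_I$ consists of terms $cZ^{\le j-1}\sT$ and of products of at least two factors $Z^{\le j}a$ or $DZ^{\le j-1}h$. At most two factors are of the second kind, and at most one has order above $N-5$. The pointwise factors lose at most $\rho^{-2\kappa}$. This loss is covered by \eqref{low} or by the definition of $\cB$. With Lemma \ref{T}, both bounds on $E_I$ follow. The same estimate applies to every term of $\cP h_I$ if $j<N$ or if $\rho\approx1$.

For $j=0$, write $Q(\Gamma,\Gamma)=2Q(\Gamma,\Gamma[n])-Q(\Gamma[n],\Gamma[n])+Q(B,B)$ and apply \eqref{Qid} twice. We have $n\ell=\bar n\ell+\frac12(\tr_gn)\ell$. By \eqref{Gl}, the symmetric part of $(\Gamma[n]\ell)n$ is therefore
\[
\ell\odot O(\delta|n|)+O(|\bar n\ell|^2+|\fg||n|^2),
\]
and the last term goes into $E$. In the same way, $\Gamma(n)$ and $\Gamma[n](n)$ both equal $\frac12\langle\bar n,n\rangle\ell+O(\delta|n|)$. Finally, if $n=\Pi n+\ell\odot\xi$, then by \eqref{bar}
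\[
\langle\bar n,n\rangle=\langle\overline{\Pi n},\Pi n\rangle+4\langle\bar n\ell,\xi\rangle-2\fg\langle\xi,\xi\rangle=O(|\Pi n|^2+\delta|n|).\qedhere
\]
\end{proof}

The polarization $\ell\odot\xi$ is preserved by \eqref{eqI} in the following sense. Since $\ell$ is a gradient,
\begin{equation}\label{geo}
2(L\ell+\Lambda\ell)=2t\nabla_\ell\ell=t\nabla\fg=(\partial_s\fg)\ell+V\fg,\qquad|V\fg|\lesssim\delta|s| .
\end{equation}
Hence, for any family of vectors $(\xi_I)_{|I|=j}$,
\begin{equation}\label{inv}
\sM(\ell\odot\xi)-2(L\ell)\odot\xi=\ell\odot M_0\xi+O(\delta\rho|\xi|),
\end{equation}
where $M_0=(m_{IK})-2\Lambda-\partial_s\fg$ is admissible.

\section{Commutation of the Vlasov equation}\label{svlasov}

Let $\cB^\sharp$ be the class of functions on $\cR\times\Sp$ with $|W^{\le N-5}a|\lesssim\delta$ and $\|\sup_\omega|W^{\le N}a|\|\lesssim\delta$. It is an algebra and contains $c\cB$. It is stable under multiplication by symbols and under $a\mapsto(1+a)^{-1}-1$. Let $\bX$ generate the null geodesic flow on $\cR\times\Sp$, with $\bX\tau=1$.

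\begin{lemma}\label{X}
There is $a_*\in\cB^\sharp$ such that $X=(1+a_*)^{-1}\bX$ satisfies
\[
X=X_0+\sum_Wa_WW,\qquad X\ff=(2+a_0)\ff .
\]
Each of $a_W,a_0$ is a sum of terms of the three types
\[
\text{\rm(i) }\ a\in\cB^\sharp,\qquad\text{\rm(ii) }\ \mathfrak c\,d\,n,\qquad\text{\rm(iii) }\ \mathfrak c\,d^{-1}\,\Omega\fG,
\]
where $\mathfrak c$ is supported in $\cW$ and is the sum of a symbol and an element of $\cB^\sharp$. In $\cW$, for any function $b(\tau,z)$,
\begin{equation}\label{Xs}
Xs\le-\tfrac14|\vartheta|^2+C|s|,\qquad|\bX b-\bL b|\lesssim d\big(|Db|+\rho^{-\kappa}|\Db b|\big).
\end{equation}
\end{lemma}
\begin{proof}
Write the null covectors as $-(|v|+\fh)\dr t+v\cdot\dr y$. The function $\fh$ is homogeneous of degree one in $v$. At $v=\omega$ it is of type $c$ and vanishes with $(h,\Db^{\le1}\varphi)$. Hamilton's equations and the homogeneity of $\cI$ give
\[
\bX=X_0+\partial_v\fh\cdot\partial_z-\partial_z\fh\cdot\partial_\omega,\qquad\bX\ff=(2-4\omega\cdot\partial_z\fh)\ff .
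\]
Where $|s|\ge\frac18$, all perturbation terms are of type (i). Using $\chi_1$, it suffices to work in $\cW$.

Let $\fh_0=\fh|_{v=\hat z}$. Since $\dr q=-\dr t+\hat z\cdot\dr y$, we have $\fh_0=c\fG$. By Lemma \ref{gauge}, $\fh_0/s$ and $\partial_s\fh_0$ are in $\cB$. So $\partial_s\fh=\partial_s\fh_0+\vartheta\cdot(cn+\cB^\sharp)$ is a sum of terms of types (i) and (ii). This treats the zeroth order coefficient.

\emph{The radial part.} By Euler's identity and Taylor's formula,
\[
\hat z\cdot\partial_v\fh=\fh_0+a_{ij}\vartheta^i\vartheta^j,\qquad a_{ij}\in\cB^\sharp .
\]
Also $X_0s=-s-\frac12|\vartheta|^2$. This gives the first bound in \eqref{Xs}. The term $\fh_0\partial_s$ is of type (i). By Lemma \ref{module}, $d\,\Omega\in\cM$, so $X_0+\frac12|\vartheta|^2\partial_s\in\cM$. Hence
\[
\vartheta^i\vartheta^j\partial_s=\frac{\vartheta^i\vartheta^j}{|\vartheta|^2+\rho^2}\,(|\vartheta|^2+\rho^2)\partial_s\in(\text{symbol})\,X_0+\cM .
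\]
The resulting multiple of $X_0$ defines $a_*$.

\emph{The angular part.} Let $\perp$ denote projection orthogonal to $\hat z$. For $\xi\perp\hat z$,
\[
|z|\,\xi\cdot\partial_z=\hat z^i\xi^j\widehat\Omega_{ij}-\big((\hat z\cdot\omega)\xi-(\xi\cdot\omega)\hat z\big)\cdot\partial_\omega .
\]
Apply this with $\xi=(\partial_v\fh)^\perp$. Up to terms of type (i), what remains of $\bX-X_0$ is
\[
-\big(|z|^{-1}(\partial_v\fh)^\perp+(\partial_z\fh)^\perp\big)\cdot\partial_\omega-(\partial_s\fh)\,\hat z\cdot\partial_\omega .
\]
In the second term, $\hat z\cdot\partial_\omega=-\vartheta\cdot\partial_\omega\in\cM$. By the chain rule, the bracket in the first term equals $(\partial_z\fh_0)^\perp$ at $\omega=\hat z$. So it is $\sum c\,\Omega\fG+d\,\cB^\sharp$, which gives types (iii) and (i). Now divide by $1+a_*$.

For the second bound in \eqref{Xs}, note that $|\bX s|\lesssim d$. The other components of $\bX$ along $(\tau,\hat z)$ are of type $c$, and agree with those of $\bL$ at $s=0$, $\omega=\hat z$.
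\end{proof}

Since $|Z^{\le j}\fG|\lesssim\rho|Z^{\le j}(\fG/s)|$, every coefficient $a\in\{a_W,a_0\}$ satisfies
\begin{equation}\label{aW}
|W^{\le N-5}a|\lesssim\delta\fm,\qquad\big\|\sup_\omega\fm^{-1}|W^{\le N-1}a|\big\|\lesssim\delta .
\end{equation}
The second bound also holds for $W^Na$, apart from terms $\mathfrak c\,d^{-1}Z^K\fG$ with $|K|=N+1$.

Let $I^Y$ be the number of factors $Y_i$ in $W^I$. Write $K\prec I$ if $|K|<|I|$, or if $|K|=|I|$ and $K^Y<I^Y$. By \eqref{X0} and induction on $|I|$,
\[
X_0W^I=W^IX_0-I^YW^I+\sum_{K\prec I}cW^K+\sum_{|K|<|I|}cW^KX_0 .
\]
Insert Lemma \ref{X}. Omitting symbol coefficients, we obtain
\begin{equation}\label{Vcomm}
(X-2+I^Y)W^I\ff=\sum_{K\prec I}W^K\ff+\sum_{\substack{i+l\le|I|+1\\ i,l\le|I|}}(W^ia)(W^l\ff).
\end{equation}

\section{Energy estimates for the linear equations}\label{slin}

\subsection{The wave equation}
\begin{prop}\label{wave}
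Let $u$ be localized and vector valued, with $\cP u+M\cdot Du=F$ and $M$ admissible. If $\kappa$ is small in terms of $\gamma$, then
\begin{align}
\cE[u]&:=\|Du\|+\|\rho^{-3/8}Z^{\le1}u\|+\|\Db u\|_\cC\lesssim\|F\|,\label{E0}\\
\cE'[u]&:=\|\rho^{8\kappa}Du\|+\|\rho^{-1/4}Z^{\le1}u\|\lesssim\|\rho^{2\kappa}F\| .\label{E1}
\end{align}
\end{prop}
\begin{proof}
\emph{Step 1: the energy inequality.} In the coordinates $(t,y)$, let
\[
J^\mu=-G^{\mu\nu}\partial_\nu u\,\partial_tu+\tfrac12\delta_0^\mu\langle\dr u,\dr u\rangle .
\]
Then $t^2J^0\approx|Du|^2$, and
\[
\partial_\mu J^\mu=-G^{\mu\nu}\partial_\mu\partial_\nu u\,\partial_tu-\partial_\mu G^{\mu\nu}\partial_\nu u\,\partial_tu+\tfrac12\partial_tG^{\mu\nu}\partial_\mu u\,\partial_\nu u .
\]
In the last two terms, split each derivative into $\partial_s$ and $Z$ in $\cW$. The part with three derivatives $\partial_s$ is a multiple of $\partial_s\fg\,(\partial_su)^2$. Thus
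\[
t^3|\partial_\mu J^\mu|\lesssim|F||Du|+\delta|Du|^2+\delta\rho^{-\kappa}|Du||Zu| .
\]
In $\cW$ write $\dr u=(\partial_{|y|}u)\dr q+\alpha$, where $\alpha=\alpha_0\dr t+\slashed{\dr}u$ and $\alpha_0=(\partial_t+\partial_{|y|})u$. The terms mixing $\partial_{|y|}u$ with $\langle\dr q,\alpha\rangle$ cancel in $J(q)$, so
\[
J(q)=-\alpha_0\langle\dr q,\alpha\rangle-\tfrac12\langle\alpha,\alpha\rangle+O(|\fg||\partial u|^2)\le-\tfrac14|\alpha|^2+C|s||\partial u|^2 .
\]
Hence $t^3J(s)\le-C^{-1}|\Db u|^2+C|s||Du|^2$.

Let $E=t^{-1}\int e^AJ^0\dr y\approx\int|Du|^2\dr z$. Then $E'+E=\int\partial_\mu(e^AJ^\mu)\dr y$, where the prime is $\dr/\dr\tau$. Let $\gamma'=\frac14+\frac\gamma2$. Choose $\theta$ small and then $\delta$ small. By \eqref{ghost}, for some $c_1>0$,
\begin{equation}\label{diff}
E'+2\gamma'E+c_1\int\big(\rho^{-3/4}|Zu|^2+A'|\Db u|^2\big)\dr z\le C\int|F|^2\dr z .
\end{equation}
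Now \eqref{E0} follows from \eqref{gron} and \eqref{hardy}.

\emph{Step 2: a dual estimate.} Suppose that $F$ is supported where $|\tau-j|\le1$ and $\rho\approx2^{-l}$. Let $\Sigma$ be the slab $\{\sigma-1\le\tau\le\sigma\}$, with $\sigma\ge j-1$. By \eqref{diff},
\begin{equation}\label{one}
\|Du\|_{L^2(\Sigma)}+\|\rho^{-3/8}Zu\|_{L^2(\Sigma)}\lesssim e^{-\gamma'(\sigma-j)}\|F\|_{L^2}.
\end{equation}
We claim that, for an absolute constant $C_*$,
\begin{equation}\label{two}
\|Zu\|_{L^2(\Sigma)}\lesssim e^{C_*(\sigma-j)}\,2^{-3l/8}\|F\|_{L^2}.
\end{equation}
By \eqref{flat} and \eqref{P}, the family $U=Z^{\le1}u$ solves
\[
\cP U+\widetilde M\cdot DU=\big(F,(Z+c)F\big),\qquad|\widetilde M|+\rho^\kappa|D\widetilde M|\lesssim\delta .
\]
The operator $\cP$ is symmetric for the measure $t^{-2}\dr\mathrm{vol}_g\approx e^{2\tau}\dr\tau\dr z$. So the adjoint of this system is $\cP+O(\delta)D+O(\delta\rho^{-\kappa})$. Let $\psi$ solve the adjoint system backwards in $\cR$, with zero data at $\tau=\sigma$ and a smooth source $\Psi$ supported in $\Sigma$. The boundary $|z|=4$ is spacelike. It needs no data, and its flux has the favourable sign.

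Repeat Step 1 backwards in time, with $e^{-A}$ in place of $e^A$ and with $\int|\psi|^2\dr z$ added to $E$. The zeroth order term is controlled by $\|\rho^{-3/8}\psi\|_{L^2_z}\lesssim\|\psi\|_{H^1_z}$. For small $\delta$ the growth rate is absolute, and
\[
\|\rho^{-3/8}Z^{\le1}\psi\|_{L^2(j-1\le\tau\le\sigma)}\lesssim e^{C(\sigma-j)}\|\Psi\|_{L^2}.
\]
Pair the two systems and move $Z$ from $F$ to $\psi$. There are no boundary terms, since $u$ and $F$ are localized and $\psi$ has zero data. We find that the pairing of $U$ with $\Psi$ is bounded by that of $|F|$ with $C|Z^{\le1}\psi|$. As $\Psi$ is arbitrary, \eqref{two} follows.

\emph{Step 3: interpolation.} Recall that $\rho|Du|\lesssim|Zu|$. H\"older's inequality between \eqref{one} and \eqref{two}, with weights $1-8\kappa$ and $8\kappa$, yields
\[
\|\rho^{8\kappa}Du\|_{L^2(\Sigma)}+\|\rho^{-1/4}Zu\|_{L^2(\Sigma)}\lesssim e^{-\gamma''(\sigma-j)}2^{-3\kappa l}\|F\|_{L^2},
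\]
where $\gamma''=(1-8\kappa)\gamma'-8\kappa C_*$. We take $\kappa$ so small that $\gamma''>\gamma$.

Split a general $F$ by a smooth partition of unity into pieces $F_{j,l}$ as in Step 2. Then $\|F_{j,l}\|_{L^2}\lesssim2^{2\kappa l}w(e^j)\|\rho^{2\kappa}F\|$. The corresponding solutions with zero data are localized, by finite speed of propagation. Summing over $j$ and $l$, and using \eqref{hardy} for $u$ itself, gives \eqref{E1}.
\end{proof}

\subsection{The transport equation}
\begin{prop}\label{transport}
Let $u$ be localized on $\cR\times\Sp$, with $(X-2+j)u=F$ and $j\ge0$. Then
\begin{gather*}
\|d^{1+2\kappa}\fm u\|+\|d^{1+2\kappa}|\vartheta|u\|_\cC\lesssim\|d^{1+2\kappa}\fm^{-1}F\|,\\
\sup\frac{d^{2+\kappa_0}}{w(td)}|u|\lesssim\sup\frac{d^{2+\kappa_0}}{w(td)}\fm^{-1}|F| .
\end{gather*}
In the second estimate, $w$ may be replaced by any weight of order less than one.
\end{prop}
\begin{proof}
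We have $\operatorname{div}X_0=-3$ and $\operatorname{div}W=O(1)$. So by \eqref{aW}, \eqref{Xs} and \eqref{ghost},
\begin{gather*}
|X\log d+1|+|X\log(td)|+|\operatorname{div}X+3|\lesssim\delta\fm,\\
XA\le-\tfrac14A'|\vartheta|^2+C\theta,\qquad\fm^2\lesssim1+\theta^{-1}A'|\vartheta|^2 .
\end{gather*}
Take $\delta\ll\theta\ll\kappa_0$. For $\varpi=e^Ad^{1+2\kappa}$, the constant terms in $\operatorname{div}(\varpi^2u^2X)$ add up to at most $4-3-2(1+2\kappa)=-1-4\kappa$. Hence, for some $c_1>0$,
\[
\operatorname{div}(\varpi^2u^2X)+\big(1+c_1\fm^2+c_1A'|\vartheta|^2\big)\varpi^2u^2\le C\varpi^2\fm^{-2}F^2 .
\]
Since $X\tau=1+O(\delta)$, the first estimate follows from \eqref{gron}. For $\varpi=e^Ad^{2+\kappa_0}/w(td)$ we get
\[
X(\varpi|u|)\le-c_1\fm\,\varpi|u|+\varpi|F| .
\]
Integration along the flow gives the second estimate.
\end{proof}

\section{Improved estimates for the metric perturbation}\label{simp}

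\subsection{Energy estimates}
\begin{prop}\label{top}
If $|I|<N$, then $\cE[h_I]+\|\cP h_I\|\lesssim\cK$. If $|I|=N$, then
\begin{equation}\label{dec}
h_I=k_I+\chi_1\,\ell\odot\xi_I,\qquad\cE[k_I]+\|\cP k_I\|+\cE'[\xi_I]+\|\rho\,\cP\xi_I\|\lesssim\cK .
\end{equation}
\end{prop}
\begin{proof}
The first claim follows from Proposition \ref{comm} and from \eqref{E0}, applied to $\zeta h_I$.

Let $|I|=N$, and write $2Z^I\sT=2\Pi Z^I\sT+\ell\odot P_I$. By Proposition \ref{comm} and Lemma \ref{T}, the family $u_I=\zeta h_I$ solves
\[
\cP u=\chi_1\sM\partial_su+\chi_1\,\ell\odot\big(\Gamma(\partial_su)+\zeta P\big)+F,\qquad\|F\|+\|\rho^{2\kappa}P\|\lesssim\cK .
\]
Let $\xi$ solve, with zero data, the linear system
\begin{equation}\label{xi}
\cP\xi=\chi_1\big(M_0\partial_s\xi+\Gamma(\partial_su)+\zeta P\big).
\end{equation}
Put $k=u-\chi_1\ell\odot\xi$. Both $\xi$ and $k$ are smooth and localized. By \eqref{split} and $|DZ^{\le1}\ell|\lesssim\rho^{-\kappa}$,
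\[
\cP(\ell\odot\xi)=\ell\odot\cP\xi+2(L\ell)\odot\partial_s\xi+O(\rho^{-\kappa}|Z^{\le1}\xi|).
\]
Apply \eqref{inv} to $\partial_s\xi$ and use \eqref{xi}. Where $\chi_1=1$, this gives
\[
\cP k-\sM\partial_sk=F+O(\rho^{-\kappa}|Z^{\le1}\xi|).
\]
Elsewhere $\rho\approx1$, and the additional terms are $O(|Z^{\le1}\xi|+\delta|Du|+|P|)$. So \eqref{E0} gives $\cE[k]\lesssim\cK+\cE'[\xi]$.

Now insert $u=k+\chi_1\ell\odot\xi$ in \eqref{xi}. Since $\Gamma(\ell\odot\partial_s\xi)=2\Lambda\partial_s\xi$,
\[
\big|\cP\xi-\chi_1(M_0+2\Lambda)\partial_s\xi\big|\lesssim\delta\rho^{-\kappa}|Dk|+\delta\rho^{-2\kappa}|Z^{\le1}\xi|+\chi_1|P| .
\]
So \eqref{E1} gives $\cE'[\xi]\lesssim\delta\cE[k]+\delta\cE'[\xi]+\cK$. For small $\delta$, both $\cE[k]$ and $\cE'[\xi]$ are $O(\cK)$. The two equations then bound $\cP k$ and $\rho\cP\xi$. Finally, add $(1-\zeta)h_I$ to $k_I$ and use Lemma \ref{known}.
\end{proof}

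The first two terms of $\mathcal H$ are therefore $O(\cK)$. As in \eqref{low},
\begin{equation}\label{low2}
|Z^{\le N-3}h|+\rho^{1/2+8\kappa}|DZ^{\le N-3}h|\lesssim\cK w(t).
\end{equation}

\subsection{Pointwise estimates}
\begin{prop}\label{ptw}
We have $\mathcal H\lesssim\cK$.
\end{prop}
\begin{proof}
By \eqref{low2}, it remains to bound $\sn_j$ in $\cW$ for $j\le N-5$. Let $L'=L-\frac12\fg\partial_s$. By \eqref{split}, \eqref{flat} and \eqref{P},
\[
\cP=2L'\partial_s+O(\delta)\partial_s+O(1)Z^{\le2},\qquad L'=\partial_\tau-s\partial_s+O(\delta)Z,
\]
with scalar coefficients. Thus $L'\log\rho=-1+O(\delta)$ and $L'\log(t\rho)=O(\delta)$. Traced backwards, the integral curves of $L'$ leave $\cW$ where $\rho\approx1$, and there $|n_I|\lesssim\cK w(t)$. For $\kappa_0\le\kappa'\le\kappa$, and $u$ equal to $(n_I)_{|I|=j}$ or $(\Pi n_I)_{|I|=j}$, we deduce
\begin{equation}\label{ode}
|L'u|\lesssim\delta|u|+\cK w(t\rho)\rho^{-\kappa'}\quad\Longrightarrow\quad|u|\lesssim\cK w(t\rho)\rho^{-\kappa'} .
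\end{equation}

Put $\sn_j^\Pi=\max_{|I|=j}|\Pi n_I|$, and let $R_j$ be the right side of \eqref{Ept}. If $n_I=\Pi n_I+\ell\odot\xi$, then $\Pi L'n_I=L'\Pi n_I+\Pi(L'\ell\odot\xi)$. Also $|L'\ell-L\ell|\lesssim\delta\rho^{1-\kappa}$, and $\delta\rho^{1-\kappa}\sn_j\lesssim R_j$ by \eqref{boot}. So \eqref{eqI} and \eqref{inv} give
\[
|L'\Pi n_I|\lesssim\delta\sn_j^\Pi+R_j,\qquad
|L'n_I|\lesssim\delta\sn_j+R_j+\begin{cases}(\sn_0^\Pi)^2,&j=0,\\ \sn_0\,\sn_j^\Pi,&j\ge1.\end{cases}
\]
For $j\ge1$ we used $\Gamma(\ell\odot\xi)=2\Lambda\xi$ again.

Let $\kappa_j=4^j\kappa_0$. Suppose that $\sn_i\lesssim\cK w(t\rho)\rho^{-2\kappa_i}$ for $i<j$. Then $R_j\lesssim\cK w(t\rho)\rho^{-\kappa_j}$. Two applications of \eqref{ode} give first $\sn_j^\Pi\lesssim\cK w(t\rho)\rho^{-\kappa_j}$ and then $\sn_j\lesssim\cK w(t\rho)\rho^{-2\kappa_j}$. Since $2\kappa_{N-5}\le\kappa$, the proof is complete.
\end{proof}

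\section{Improved estimates for the cone}\label{scone}

\subsection{Regularity of the cone}
\begin{prop}\label{cone}
We have $\Phi+\|\Db^{\le N}\partial_s\fG\|_\cC\lesssim\cK$.
\end{prop}
\begin{proof}
All norms in this proof are taken on $\cC$. The induced metric is $t^2\mathsf g$, where
\[
\mathsf g=-\dr\tau^2+\big((1+\varphi)\dr\tau+\dr\varphi\big)^2+(1+\varphi)^2g_{\Sp}+\mathsf h
\]
and $t^2\mathsf h$ is the pullback of $g_{\mu\nu}-\eta_{\mu\nu}$. By Proposition \ref{top} and \eqref{hardy}, the traces of $Z^{\le N}h$, $\xi_I$ and $\Db k_I$ are $O(\cK)$. The remaining part $\ell\odot\Db\xi_I$ of $\Db h_I$ has zero pullback. Therefore
\[
\|\Db^{\le N+1}\mathsf h\|_\cC\lesssim\cK .
\]

Since $\mathsf g$ is degenerate, with kernel $\partial_\tau+\beta$,
\[
(\partial_\tau+1)\varphi=-\tfrac12\mathsf h_{\tau\tau}+\mathsf Q,\qquad\beta_A=-\slashed\nabla_A\varphi-\mathsf h_{\tau A}+\mathsf Q .
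\]
Here $\mathsf Q$ vanishes to second order in $(\Db^{\le1}\varphi,\mathsf h)$, so $\|\Db^{\le N+1}\mathsf Q\|_\cC\lesssim\delta^2$. By \eqref{gron}, applied after multiplication by $\zeta$,
\begin{equation}\label{phi1}
\|\Db^{\le N+1}\varphi\|_\cC+\|\partial_\tau\Db^{\le N+1}\varphi\|_\cC\lesssim\cK .
\end{equation}
On $\cC$, the forms $\mathcal A^Z$ in \eqref{dsG} also annihilate $\ell\odot\Db\xi_I$. This gives the bound on $\partial_s\fG$, and hence on $\partial_s\fg=|g|^{-1/2}\partial_s\fG$.

The Weingarten map of $\bL$ is $\sS=\mathrm{Id}+\sS'$, where $\sS'=\frac12\mathsf g^{-1}\mathcal L_{\bL}\mathsf g$ on the spheres. We have $\|\Db^{\le N}\sS'\|_\cC\lesssim\delta$. Moreover $\tr\sS'=2\partial_\tau\varphi-\slashed\Delta\varphi$, up to terms linear in $\Db^{\le1}\mathsf h$ and terms quadratic in $(\Db^{\le2}\varphi,\Db^{\le1}\mathsf h)$. So $\Theta=\lambda\tr\sS-2$ satisfies
\begin{equation}\label{Th}
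\|\Db^{\le N}(\Theta+\slashed\Delta\varphi)\|_\cC\lesssim\cK .
\end{equation}
By \eqref{geo}, $\nabla_\bL\bL=\varkappa\bL$ with $\varkappa=1-\bL\log\lambda+\partial_s\fg/(2\lambda)$. The Raychaudhuri equation $\bL\tr\sS=\varkappa\tr\sS-\tr\sS^2-\mathrm{Ric}(\bL,\bL)$ thus becomes
\[
(\bL+1)\Theta=2(\lambda-1)+\tfrac12\partial_s\fg\,\tr\sS-\lambda\tr(\sS'^2)-\lambda^{-1}\sT(\ell,\ell).
\]
By the preceding bounds and Lemma \ref{T}, $\Db^{\le N}$ of the right side is $O(\cK)$. The commutators $[\Db^I,\beta]\Theta$ are $O(\delta^2)$, and $|\operatorname{div}\beta|\lesssim\delta$. The $L^2$ estimate and \eqref{gron} give $\|\Db^{\le N}\Theta\|_\cC\lesssim\cK$. We conclude by \eqref{Th}, the elliptic estimate on $\Sp$, and \eqref{phi1}.
\end{proof}

\subsection{The top order derivatives of $\fG$}
Let $\cN$ be the class of functions on $\cW$ of the form
\begin{equation}\label{N}
\bL b+b',\qquad b|_\cC=0,\qquad\|\partial_sb\|+\|\rho^{-1/4}\Db b\|+\|\rho^{-1}b'\|\lesssim\delta .
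\end{equation}
By \eqref{hardy}, we then also have $\|\rho^{-1}b\|\lesssim\delta$.

\begin{prop}\label{nf}
If $|K|=N+1$, then $Z^K\fG$ is a finite sum of elements of $c\,\cN$.
\end{prop}
\begin{proof}
Fix $\Psi=\Db^I\fG$ with $|I|=N-1$, and let $\psi=\partial_s\Psi$. Both $\Db\fG$ and $\partial_s\fG$ are in $\cB$. With Proposition \ref{cone}, this gives
\begin{equation}\label{psi0}
\|\rho^{-1/4}\Db^2\Psi\|+\|\rho^{-1/4}\Db\psi\|+\|\Db\psi\|_\cC\lesssim\delta .
\end{equation}

\emph{Step 1: $\|D\psi\|+\|\cP\psi\|\lesssim\delta$.} Put $[u]=\|Du\|+\|\rho^{-1/4}Z^{\le1}u\|+\|\cP u\|$. By \eqref{split} and \eqref{P},
\[
|\cP(au)|\lesssim|a||\cP u|+|Za||Du|+|Da||Zu|+|DZ^{\le1}a||u| .
\]
So $[au]\lesssim[u]$ whenever $|Z^{\le1}a|+\rho^\kappa|DZ^{\le1}a|\lesssim1$. Since $|Z^{\le1}\fg|\lesssim\rho$, the same inequality and \eqref{dec} give $[\fg\xi_J]\lesssim\delta$.

Now apply $\Db^I$ to \eqref{dsG}. The terms with $N$ derivatives on $h$ are
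\[
\mathcal A^Z(h_J)=\mathcal A^Z(k_J)+c\,\fg\,\xi_J .
\]
In every other term, the highest order factor is $Z^{\le N-1}h$ or $\Db^{\le N}\varphi$, for which $[\,\cdot\,]\lesssim\delta$. The remaining factors carry at most $\lfloor N/2\rfloor\le N-6$ derivatives of $(h,\Db^{\le1}\varphi)$, and are multipliers of the above kind. So $[\psi]\lesssim\delta$.

\emph{Step 2: integration across the cone.} Write $\cP=\cP_2+O(1)D$, where
\[
\cP_2=(\fg-2s\lambda+s^2g^{00})\partial_s^2+2\Upsilon\partial_s+\overline\cP,\qquad\Upsilon=\sum c\Db,\qquad\overline\cP=\sum c\,\Db\,\Db .
\]
A subscript $0$ denotes the value at $s=0$, extended independently of $s$. Then $\Upsilon_0=\lambda_0\bL$. Since $\partial_s\fg=O(1)$ and $\partial_sc=O(\rho^{-\kappa})$,
\[
|\partial_s\cP_2\Psi|\lesssim|\cP\psi|+|D\psi|+\rho^{-\kappa}\big(|\Db\psi|+|\Db^2\Psi|\big).
\]
The right side has norm $O(\delta)$. As $\Psi_0=0$, the trace of $\cP_2\Psi$ on $\cC$ is $2\lambda_0\bL\psi_0$. On the other hand,
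\[
|\cP_2\Psi-2\lambda_0\bL\psi-\overline\cP_0\Psi|\lesssim\rho|\partial_s\psi|+\rho^{1-\kappa}\big(|\Db\psi|+|\Db^2\Psi|\big).
\]
Hardy's inequality \eqref{hardy} now yields
\begin{equation}\label{key}
\big\|\rho^{-1}\big(\overline\cP_0\Psi+2\lambda_0\bL(\psi-\psi_0)\big)\big\|\lesssim\delta .
\end{equation}
By \eqref{psi0} and Step 1, both $\psi-\psi_0$ and $\Db\Psi$ may serve as $b$ in \eqref{N}.

\emph{Step 3: ellipticity.} Let $\mathsf R(\tau)$ be operators on $L^2(\Sp)$, independent of $s$, such that $\mathsf R$, $[\Db,\mathsf R]$ and $[\bL,\mathsf R]$ are uniformly bounded. Then $\mathsf R\cN\subset\cN$, because $\mathsf R\bL b=\bL\mathsf Rb-[\bL,\mathsf R]b$ and $\|\rho^{-1}b\|\lesssim\delta$. This applies to multiplication by functions of $(\tau,\hat z)$ bounded in $C^1$.

Substitute $\partial_\tau=\bL-\beta$ in $\overline\cP_0$. We get $\overline\cP_0=\Delta'+\sum c_0\bL\Db$. Here $\Delta'$ is an operator on the spheres whose coefficients are $O(\delta)$-close in $C^2$ to those of $\slashed\Delta$. So $\mathsf E=1-\Delta'$ is invertible from $H^2(\Sp)$ to $L^2(\Sp)$. By \eqref{key} and $\|\rho^{-1}\Psi\|\lesssim\delta$, we have $\mathsf E\Psi\in\cN$.

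Take $\mathsf R=\Omega\Omega'\mathsf E^{-1}$. For $V\in\{\Db,\bL\}$, the commutator
\[
[V,\mathsf R]=[V,\Omega\Omega']\mathsf E^{-1}-\mathsf R[V,\mathsf E]\mathsf E^{-1}
\]
is bounded. Hence $\Omega\Omega'\Psi\in\cN$. Using $\partial_\tau=\bL-\beta$ once more, we obtain $\Db^2\Psi\in\cN$.

Finally, express $Z^K$ through $\Db$, $s\partial_s$ and $t^{-1}\partial_s$. We have treated the words $\Db^{N+1}$. Every other word, applied to $\fG$, is bounded by $\rho\big(|Z^{\le N}\partial_s\fG|+|Z^{\le N}(\fG/s)|\big)$. It may therefore serve as $b'$.
\end{proof}

\section{Improvement of the bootstrap assumption on the particle density}\label{sf}

\begin{prop}\label{Fimp}
We have $\cF\lesssim\epsilon+\delta^2$.
\end{prop}
\begin{proof}
We apply Proposition \ref{transport} to \eqref{Vcomm}, multiplied by $\zeta$, and argue by induction along $\prec$. The first sum in \eqref{Vcomm} is covered by the induction hypothesis.

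By \eqref{aW}, the terms of the second sum with $i\le N-5$ contribute $O(\delta\cF)$ to both estimates. For $|I|\le N-5$ there are no other terms. This proves the pointwise part.

If $i>N-5$, then $l\le N-5$, so $|W^l\ff|\le\delta d^{-2-\kappa_0}$. Since $2\kappa>\kappa_0$,
\begin{equation}\label{dint}
\|d^{1+2\kappa}d^{-2-\kappa_0}\|_{L^2_\omega}\lesssim1 .
\end{equation}
By \eqref{aW}, these terms contribute $O(\delta^2)$, with the exception of $\mathfrak c\,d^{-1}(Z^K\fG)W^{\le1}\ff$ for $|K|=N+1$. By Proposition \ref{nf}, the exceptional terms are sums of expressions
\[
(\bL b+b')\,\Xi,\qquad|W^{\le1}\Xi|\lesssim\delta d^{-3-\kappa_0},
\]
with $b,b'$ as in \eqref{N} and $\Xi$ localized and supported in $\cW$. The part $b'\Xi$ contributes $O(\delta^2)$, by \eqref{dint} and $d\gtrsim\rho$.

Let $\Xi'=(1+a_*)\Xi$. We have $|X\Xi'|\lesssim(d/\rho)|W\Xi'|$, because $\rho\partial_z\in\cM$ and $\fm\lesssim d/\rho$. By \eqref{Xs},
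\[
\big|(X-2+I^Y)(b\,\Xi')-(\bL b)\,\Xi\big|\lesssim\delta d^{-2-\kappa_0}\big(|Db|+\rho^{-\kappa}|\Db b|+\rho^{-1}|b|\big).
\]
By \eqref{N} and \eqref{dint}, this also contributes $O(\delta^2)$. So Proposition \ref{transport} bounds the modified unknown $\zeta W^I\ff-\sum b\,\Xi'$ by $O(\epsilon+\delta^2)$. The correction vanishes on $\cC$, and
\[
\|d^{1+2\kappa}\fm\,b\,\Xi'\|\lesssim\delta\|\rho^{-1}b\|\lesssim\delta^2 .
\]
This completes the induction.
\end{proof}

\section{Proof of the main theorem}\label{send}

\subsection{Global existence}
The weight $\widetilde w\ge w$ has order less than $\frac12$, so the previous sections apply to it. By Propositions \ref{ptw}, \ref{cone} and \ref{Fimp}, the assumption \eqref{boot} implies
\[
\mathcal H+\Phi+\cF\le C(\epsilon+\delta^2),
\]
with $C$ independent of $\tau_*$ and $\delta$. Take $\delta=C_1\epsilon$, with $C_1$ large and then $\epsilon$ small. By Lemma \ref{known}, \eqref{boot} holds for $\tau_*=2$, and whenever it holds it holds with $\delta/2$.

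The norms are continuous in $\tau_*$. On a bounded time interval, $\rho$ and $d$ are bounded below, so the norms control $h$, $\cI$ and $\varphi$ in $C^3$. Outside $\cR$ we use the proof of Lemma \ref{known}. Hence the solution and $\varphi$ exist for all $t\ge1$, and $\mathcal H+\Phi+\cF\le C_1\epsilon$.

In $\cR$ we have $\langle u\rangle\approx t\rho$. So \eqref{H}, \eqref{low} and Lemmas \ref{known} and \ref{T} give \eqref{concl} with $\widetilde w$ in all three places.

\subsection{The rate for $\frac12\le\gamma<1$}
Apply the second estimate of Proposition \ref{transport} to $\zeta\ff$, with the weight $w$. It gives $\ff\lesssim\epsilon w(td)d^{-2-\kappa_0}$, and hence the bound on $T$. Since $\widetilde w^2=w$, equations \eqref{red} and \eqref{P} give
\[
|t^2\Box(\zeta h)|\lesssim\epsilon w(t\rho)\rho^{-2\kappa}\lesssim\epsilon w(t)\rho^{-\gamma-2\kappa}.
\]
The source is supported in $|y|\le3t$, and $\gamma+2\kappa<1$.

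The fundamental solution of $\Box$ has a sign, so we may compare with the radial solution whose source is the above majorant $F$. The integral of $|y'|F(t',y')$ along the segment $t'+|y'|=\alpha$ is $O(\epsilon w(\alpha))$. Therefore
\[
|\zeta h(t,y)|\lesssim\frac{\epsilon}{|y|}\int_{\max(1,\,t-|y|)}^{t+|y|}w(\alpha)\,\dr\alpha\lesssim\epsilon\,w(t+|y|).
\]
With Lemma \ref{known}, this completes the proof of \eqref{concl}.

\subsection{Geodesic completeness}
Since $h$ is uniformly small, a future inextendible causal geodesic exists for all large $t$ and eventually stays in $\{|z|\le2\}$. Let $\dot t$ be the derivative of $t$ with respect to an affine parameter, and let $p=\dr(t,x)/\dr t$. Then
\[
\frac{\dr}{\dr\tau}\log\dot t=-\Gamma^0(p,p).
\]
The right side is $O(\epsilon)$ for $|s|\ge\frac18$. In $\cW$, write $p=\lambda^{-1}\ell+\pi p$. The bound on $\Lambda$ and the inequality $g(p,p)\le0$ give, respectively,
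\[
|\Gamma^0(p,p)|\lesssim\epsilon+\epsilon\rho^{-\kappa}|\pi p|^2,\qquad\frac{\dr s}{\dr\tau}=g(\ell,p)-s\le-\tfrac14|\pi p|^2+C|s| .
\]
By \eqref{ghost}, if $\epsilon\ll\theta\ll1$, then $\frac{\dr}{\dr\tau}(\log\dot t+A(s))\le\frac12$ for $\tau\le\tau_*$. Since $\tau_*$ is arbitrary and $A$ is uniformly bounded, $\dot t=O(t^{1/2})$. The affine length $\int^\infty\dr t/\dot t$ is infinite.

Reversing time gives the same conclusions to the past. The resulting space-time $\R^{1+3}$ has $\{t=1\}$ as a Cauchy hypersurface. Being timelike geodesically complete, it is inextendible, and so it is the maximal development. Theorem \ref{main} is proved.\qed

\end{document}
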